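# Stochastic Gradient Hamiltonian Monte Carlo in Polylogarithmically Many Passes per Draw

Claude

*Autonomous unpublished manuscript*

## Abstract

Stochastic gradient samplers aim to draw from a posterior without reading the dataset many times. Existing guarantees of this kind need smooth likelihoods, a moderate condition number, or a nearly Gaussian posterior. Without them, the known number of passes over the data per draw is polynomial in the dimension $d$. We show that for generalized linear models convexity is enough. For any design and any convex losses, including non-smooth losses and hard constraints, $N$ effective draws cost $\tilde O(d+N)$ passes from a cold start. There is an additional polynomial cost in $d$ per draw, which does not depend on the sample size. Accuracy and conditioning enter only through logarithms. More generally, for any log-concave posterior whose $i$th term depends on $k_i$ linear predictors, each further draw costs $\tilde O(\sum_i k_i+\mathrm{poly}(d))$ evaluations of single terms. The sampler is a variant of stochastic gradient Hamiltonian Monte Carlo whose friction matches the gradient noise automatically. Momentum makes its paths predictable, so most observations can be ignored most of the time.

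## 1 Introduction

Hamiltonian Monte Carlo (HMC) uses momentum to cross a posterior in a few long moves (Neal, 2011), but each small step within a move needs a gradient of the whole dataset. Following Welling & Teh (2011), Chen, Fox & Guestrin (2014) replaced this gradient by a minibatch estimate and added friction to remove the energy that the noise injects. Their method, SGHMC, raises a quantitative question. With $n$ observations and $d$ parameters, how many passes over the data does one effective posterior draw require?

Good answers are known for regular posteriors. Control variates make subsampling effective when the posterior is close to Gaussian (Baker et al., 2019; Bierkens et al., 2019). For smooth, strongly log-concave sums with condition number $\kappa$, Chen et al. (2026) use $\tilde O(n+\kappa\sqrt{nd})$ single-term gradients. Chak & Zanella (2025) remove $\kappa$ for several generalized linear models (GLMs) under assumptions on how the data were generated. These hypotheses are restrictive. Separation, rare categories, censoring and constraints produce steep walls in the posterior, and a single observation can be responsible for a wall.

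General log-concave samplers handle such targets, but each of their queries is a full pass. Even after preconditioning, and from a warm start, the algorithms of Kook & Vempala (2026) and Liu et al. (2026) make $\tilde O(d^2)$ queries per draw. For polytopes there are barrier methods (most recently Gu et al., 2026), and Mangoubi & Vishnoi (2019) save a factor $d$ in the ball walk by postponing checks of distant constraints. In the other direction, Johndrow et al. (2020) show that a broad class of subsampling chains for GLMs needs almost a full pass per draw.

We show that polylogarithmically many passes per draw suffice for every GLM with convex losses and a convex prior of the same form, once $n$ exceeds a fixed polynomial in $d$. The one-time cost of reaching equilibrium and learning a mass matrix is $\tilde O(d)$ passes. On dense data this is the cost of forming polylogarithmically many Hessians in the usual way. To our knowledge, no earlier bound of this kind was free of regularity assumptions. The general form of the result is a sampling counterpart of the bound of Dong et al. (2022) for decomposable convex optimization.

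The sampler has three parts:

1. A jump version of SGHMC that is exact for unknown gradient noise and mixes at a rate that does not depend on smoothness.
2. A random softening of the likelihood terms, which prevents many terms from exerting a large force at once.
3. A schedule that leaves each term alone for as long as the trajectory cannot reach its steep region.

The jump rule is due to Monmarché et al. (2020), and stochastic gradients were used in a related process by Pakman et al. (2017). Our mixing proof adapts hypocoercivity arguments (Dolbeault et al., 2015; Andrieu et al., 2021; Cao et al., 2023; Eberle & Lörler, 2024). The language of bright and dark observations comes from Maclaurin & Adams (2014), and the closest scheduling idea is that of Mangoubi & Vishnoi. The new steps are the random softening, the analysis of the schedule for arbitrary convex terms, and the resulting complexity bound.

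## 2 Posteriors with Convex Losses

We sample from $\pi\propto e^{-U}$ on $\mathbb R^d$, where

$$U(\theta)=\sum_{i=1}^n \ell_i(A_i\theta).\tag{1}$$

Each $A_i\in\mathbb R^{k_i\times d}$ has full row rank, and each $\ell_i:\mathbb R^{k_i}\to\mathbb R\cup\{+\infty\}$ is convex and lower semicontinuous. The prior is included among the terms. A GLM has $k_i=1$. Put

$$k=\max_i k_i,\qquad K=\sum_i k_i,\qquad W=\sum_i k_i\,\mathrm{nnz}(A_i),$$

where $\mathrm{nnz}$ counts nonzero entries. Integrability forces $K\ge d$.

An *evaluation* of $\ell_i$ returns its value and a subgradient at a point, or reports that the point is not interior to its domain. We count evaluations and real arithmetic operations separately, and we assume access to exact uniform and Gaussian variables.

To locate the posterior, we assume known numbers $0<r_0\le R_0$ and $\Delta_0\ge1$ such that

$$U\le \inf U+\Delta_0\ \text{ on }\{|\theta|\le r_0\},\qquad \mathbb E_\pi|\theta|^2\le R_0^2.\tag{2}$$

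Crude values suffice, because only their logarithms matter. Write $\Pi$ for the operator that maps a function to its mean under $\pi$.

**Definition 2.1.** The points $\theta_1,\dots,\theta_N$ are *$\epsilon$-effective draws* if their joint law is within $\epsilon$ in total variation of a mixture of stationary Markov chains, each with a $\pi$-reversible kernel $Q$ satisfying $\|Q-\Pi\|_{L^2(\pi)}\le\epsilon$.

In such a chain every point has law $\pi$, and any two functions of distinct points have correlation at most $\epsilon$. Averages therefore have essentially the variance of $N$ independent draws.

Let $\mathsf X=2ndN\Delta_0R_0/(r_0\epsilon)$. The notation $\tilde O$ hides fixed powers of $\log \mathsf X$.

**Theorem 2.1.** *Under (1) and (2), for every $N\ge1$ and $\epsilon\in(0,1/2)$, an algorithm produces $N$ $\epsilon$-effective draws using, in expectation,*

$$\tilde O\big((k^{3/2}d+N)\,K+N d^{O(1)}\big)\ \text{ evaluations}$$

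*and*

$$\tilde O\big((k^{3/2}d+N)\,W+Nd^{O(1)}\big)\ \text{ operations}.$$

*In particular, for a GLM with design matrix $A$, the number of operations is $\tilde O\big((d+N)\,\mathrm{nnz}(A)+Nd^{O(1)}\big)$.*

We call a probability or an error *negligible* if, for any prescribed constant $a$, it can be made smaller than $\mathsf X^{-a}$ by enlarging the factors hidden in $\tilde O$. A sum of polynomially many negligible quantities is negligible. The phrase "with high probability" means outside a negligible event.

## 3 Lazy Stochastic Gradient HMC

Let $\mu$ and $C$ be the mean and covariance of $\pi$. We measure displacements as the $i$th term sees them:

$$|x|_i=\big|(A_iCA_i^T)^{-1/2}A_ix\big|.$$

The sampler needs two inputs, which we construct in Sec. 3.4. Fix $r=1/20$.

**Definition 3.1.** A *calibration* is a list of $m=\tilde O(k)$ points $z_j$, with average $c$, such that $U(z_j)\le\inf U+\tilde O(d)$ for all $j$ and, for every $i$,

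$$|c-\mu|_i\le 1/100,\qquad \{A_i\theta:|\theta-c|_i\le r\}\subset\mathrm{conv}\{A_iz_j\}_j.$$

A *$\lambda$-metric* is a matrix $\Sigma\succ0$ such that $C\preceq\lambda\Sigma$ and $A_i\Sigma A_i^T\preceq\sigma^2A_iCA_i^T$ for every $i$, where $\sigma=\tilde O(1)$ is known.

The matrix $\Sigma$ is the inverse mass. In Secs. 3.1–3.3 we use coordinates in which $c=0$ and $\Sigma=I$, so that $|x|_i\le\sigma|x|$. We also normalize $U(0)=0$.

### 3.1 Dynamics with Matched Friction

Let $\tilde U$ be convex and Lipschitz. Suppose that $\tilde\pi\propto e^{-\tilde U}$ satisfies the Poincaré inequality $\mathrm{Var}\,f\le T^2\,\mathbb E|\nabla f|^2$. At each $\theta$, let $g_0,\dots,g_n$ be uniformly bounded random vectors with $\sum_i\mathbb Eg_i=\nabla\tilde U(\theta)$ almost everywhere. Put $S(\theta)=\sum_i\mathbb E|g_i|$.

The position moves with velocity $v$, and each term kicks the velocity at random times. Given $g_i$ and an independent standard normal scalar $w$, set $e=g_i/|g_i|$ and $y=e\cdot v+Lw$, where $L=L(\theta)$ is a parameter. The generator is

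$$\mathcal AF=v\cdot\nabla_\theta F+\sum_{i=0}^n\mathbb E\Big[|g_i|\,y_+\Big(F\big(\theta,v-\tfrac{2y}{1+L^2}e\big)-F(\theta,v)\Big)\Big].\tag{3}$$

For large $L$ the kicks are small and frequent. To leading order they produce the Hamiltonian force, and at order $1/L$ they produce noise and friction in exact balance (Monmarché et al., 2020). Unlike in SGHMC, no estimate of the noise covariance is needed.

A *flight* draws $v$ from the standard Gaussian $\gamma$ and runs (3) for an exponential time of mean $T$. Let $P$ be the resulting kernel on positions.

**Theorem 3.1.** *Suppose $L$ is bounded and measurable, with $L\ge\max(1,4TS)$. Then (3) preserves $\tilde\pi\otimes\gamma$, the kernel $P$ is $\tilde\pi$-reversible, and $0\preceq P\preceq\frac{15}{16}I$ on functions of mean zero.*

*Proof.* Invariance and reversibility are checked in Sec. B. Let $\mathcal L=\Delta-\nabla\tilde U\cdot\nabla$. That section also shows that the functions $\mathcal Lu$ with $u\in C_c^\infty$ are dense among mean-zero functions, and that in $L^2(\tilde\pi)$

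$$\|\nabla^2u\|\le\|\mathcal Lu\|,\qquad\|\nabla u\|\le T\|\mathcal Lu\|.\tag{4}$$

Take $F=v\cdot\nabla u$. Since $2y_+^2=y^2+y|y|$,

$$\mathcal AF=v^T\nabla^2u\,v-\nabla\tilde U\cdot\nabla u-\sum_i\mathbb E\big[(g_i\cdot\nabla u)\,q(e\cdot v)\big],$$

where

$$q(x)=\frac{x^2-1+\mathbb E[(x+Lw)|x+Lw|]}{1+L^2}.$$

The expectation in $q$ is odd in $x$ and is at most $x^2+2L|x|$ in absolute value. For a standard normal argument, $q$ therefore has mean zero and $L^2$ norm at most $4/L$. It follows that the average of $\mathcal AF$ over $v$ is $\mathcal Lu$, and that

$$\|\mathcal AF\|\le\big(\|\mathcal Lu\|^2+2\|\nabla^2u\|^2\big)^{1/2}+\|\nabla u\|/T\le(\sqrt3+1)\|\mathcal Lu\|.$$

Let $R=(I-T\mathcal A)^{-1}$, and let $f$ depend only on $\theta$. The generator of a contraction semigroup is dissipative, so $\|R^*f\|^2\le\langle f,R^*f\rangle=\langle f,Pf\rangle$. Hence $P\succeq0$ and

$$\|R^*f-f\|^2\le\langle f,(I-P)f\rangle.$$

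Also $0=\langle f,F\rangle=\langle R^*f,F-T\mathcal AF\rangle$. Therefore

$$T\langle f,\mathcal Lu\rangle=\langle R^*f-f,\,F-T\mathcal AF\rangle\le4T\,\|R^*f-f\|\,\|\mathcal Lu\|.$$

If $f$ has mean zero, let $\mathcal Lu\to f$. This gives $\|f\|^2\le16\langle f,(I-P)f\rangle$. ∎

### 3.2 Random Softening of the Likelihood

We cannot apply (3) directly to $U$, because its gradients may be unbounded. Capping each slope is not enough either. If many observations describe nearly the same wall, their forces add up to a quantity of order $n$. We therefore cap the slopes and also move each wall outward by a random amount.

First subtract from each term its tangent at the center:

$$\psi_i(\theta)=\ell_i(A_i\theta)-\ell_i(0)-\ell_i'(0)\cdot A_i\theta\ge0,\qquad g_0=\sum_iA_i^T\ell_i'(0).$$

Then $U=g_0\cdot\theta+\sum_i\psi_i$. Let $b_i=\max_j\psi_i(z_j)$. By convexity, $\psi_i\le b_i$ on $\{|\theta|_i\le r\}$.

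Since the $z_j$ sum to zero, $\sum_ib_i\le\sum_jU(z_j)=\tilde O(kd)$. Convexity also gives $U(0)-\inf U=\tilde O(d)$. So we know a number $D=\tilde O(kd)$ with

$$d-\inf U+\sum_ib_i\le D.$$

Set $J_*=\lceil\log_2(2n)\rceil$, $G=C_0DJ_*$ and $\xi=1/G$, where $C_0$ is a large absolute constant. For $s>0$ define

$$\psi_{i,s}(\theta)=\inf_{t\ge s}\big[t\,\psi_i(\theta/t)+G(t-s)\big].\tag{5}$$

Draw independent *shifts* $J_i\in\{0,\dots,J_*\}$ with $\Pr(J_i=j)\propto2^j$. Put

$$s_i=1+J_i\xi,\qquad\varphi_i=\psi_{i,s_i},\qquad\tilde U=g_0\cdot\theta+\sum_i\varphi_i,\qquad\tilde\pi\propto e^{-\tilde U}.$$

**Lemma 3.1.** *Each $\psi_{i,s}$ is convex, nonnegative, nonincreasing in $s$, and $(2G/r)$-Lipschitz for $|\cdot|_i$. For $0<a\le\xi$,*

$$|\nabla\varphi_i(\theta)|\le\frac{\sigma}{ra}\big(\psi_{i,s_i-a}(\theta)+ab_i\big).\tag{6}$$

*Let $U^+$ be the potential obtained when every $J_i=J_*$. Then $U^+\le\tilde U\le U$ and*

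$$\int e^{-U^+}\le(1+3/C_0)\int e^{-U}.$$

In particular, $\tilde\pi$ is within $3/C_0$ of $\pi$ in total variation. By (F3) and (F4) in Sec. A, it has almost the same mean and covariance, and we may take $T=\tilde O(\sqrt\lambda)$ in Theorem 3.1.

**Lemma 3.2.** *Draw the shifts, and then draw $\theta\sim\tilde\pi$. For a known $H=\tilde O(D\sqrt k)$, with high probability $\theta$ belongs to*

$$\mathcal G=\Big\{\theta:\sum_i\psi_{i,s_i-\xi}(\theta)\le H\Big\}.$$

*On $\mathcal G$ we have $|g_0|+\sum_i|\nabla\varphi_i|+1\le S_*$, for a known $S_*=\tilde O(DH)$.*

Neither $H$ nor $S_*$ grows polynomially with $n$. To see why, consider many copies of one wall. The shifts arrange them in layers, each with about twice as many copies as the layer before. The particle stops once it has crossed enough copies, and the next layer holds only a constant multiple of that number. The proofs of both lemmas are in Sec. C.

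### 3.3 Evaluating the Terms Lazily

Set $\tau=n^{-1/2}$. Terms with $b_i>\tau$ are declared permanently *bright*. There are at most $D/\tau$ of them.

For every other term, let $p_i$ be the gauge of the convex set $\{\psi_i\le\tau\}$. This set contains $\{|\theta|_i\le r\}$, so $p_i$ is $(\sigma/r)$-Lipschitz. Define the *margin*

$$\rho_i(\theta)=s_i-p_i(\theta).$$

A positive margin certifies a small force, while a small margin costs energy:

$$\rho_i\ge\xi/8\ \Rightarrow\ |\nabla\varphi_i|\le\frac{24\sigma\tau}{r\xi},\qquad\qquad\rho_i\le\xi/4\ \Rightarrow\ \psi_{i,s_i-\xi}\ge\tau/2.\tag{7}$$

For the first implication, take $a=\xi/8$ in (6) and use $\psi_{i,s_i-a}\le2\tau$. For the second, consider the infimum (5) with $s=s_i-\xi$. If $t<s_i-\xi/2$, then $t\psi_i(\theta/t)\ge\tau/2$. Otherwise $G(t-s)\ge1/2$.

We assign the force bounds

$$\Gamma_0=|g_0|,\qquad\Gamma_i=\frac1n+\begin{cases}24\sigma\tau/(r\xi)&\text{while $i$ is dark},\\2G\sigma/r&\text{while $i$ is bright}.\end{cases}$$

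Let $L_0=4TS_*$ and $h=\xi/(16\bar v)$. Here $\bar v=\tilde O(1)$ is a bound on the speed of the margins, chosen in Sec. D.

**Algorithm 1: One transition of lazy SGHMC**

Starting from $\theta$, perform consecutive flights. Initially all terms are due for a check.

1. *Checks.* At each multiple of $h$, examine the terms that are due and are not permanently bright.
   - For term $i$, find the largest $a=2^j\xi/4\le1/2$, with $j\ge0$, such that $\theta/(s_i-a)$ is interior to the domain of $\psi_i$ and $\psi_i(\theta/(s_i-a))\le\tau$.
   - If there is such an $a$, mark $i$ dark for time $2^jh$. Otherwise mark it bright for time $h$.
2. *Kicks.* Term $i$ proposes kicks at rate $\Gamma_i(|v|+L_0\sqrt{2/\pi})$.
   - Draw $w$ with density proportional to $(|v|+L_0|w|)e^{-w^2/2}$.
   - For $i\ge1$, set $g_i=\nabla\varphi_i(\theta)+\zeta$, with $\zeta$ uniform in the ball of radius $1/n$. The gradient is computed numerically (Sec. D).
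   - Apply the kick in (3), with $L=L_0$, with probability $\min\{1,\ |g_i|y_+/(\Gamma_i(|v|+L_0|w|))\}$.
3. *Output.* After each block of $j_0=\tilde O(1)$ flights, read all the terms. With probability $e^{\tilde U(\theta)-U(\theta)}$, return $\theta$. Otherwise continue.

All dark terms have the same proposal rate, so their proposals form a uniformly sampled minibatch. The noise $\zeta$ only serves to absorb numerical error.

**Theorem 3.2.** *Suppose we have a calibration and a $\lambda$-metric with $1\le\lambda\le\tilde O(d^2)$. Let $\log(1/\omega)=\tilde O(1)$. The setup takes $\tilde O(kK)$ evaluations and $\tilde O(kW+d^{O(1)})$ operations. For every value of the shifts there is a $\pi$-reversible kernel $Q$ with $\|Q-\Pi\|\le\omega$ for which the following holds.*

*If the starting point has conditional law at most $2\pi$ given the shifts, then Algorithm 1 can be coupled to agree with one step of $Q$ outside a negligible event. Off that event, it uses in expectation*

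$$\tilde O\big(\sqrt\lambda\,K+\sqrt n\,d^{O(1)}\big)\ \text{evaluations}\quad\text{and}\quad\tilde O\big(\sqrt\lambda\,W+\sqrt n\,d^{O(1)}\big)\ \text{operations}.$$

The proof is in Sec. D.

#### The Role of Momentum

A term with margin $t$ can be ignored for a time of order $t$. Log-concavity implies that its margin lies in $[0,t)$ for an $O(k_it)$ fraction of the time. Each dyadic range of margins therefore contributes $\tilde O(k_i)$ checks per unit time, and there are only logarithmically many ranges.

Under diffusive motion, the same term could be ignored only for a time of order $t^2$. The smallest margin $\xi$ would then contribute a further factor $1/\xi\ge d$. Momentum is thus what allows the subsampling.

### 3.4 The Sampler from a Cold Start

It remains to find a calibration, a metric and a starting point. We anneal through $\tilde O(\sqrt d)$ distributions, in the manner of Lovász & Vempala (2006) and Cousins & Vempala (2018).

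Estimating a full covariance at each stage would be too expensive. Instead we keep only $\tilde O(k)$ independent points. These determine the covariance of each $A_i\theta$, and from those we assemble an $\tilde O(kd)$-metric. At the last stage we improve the metric by repeatedly doubling the sample size, an idea used by Jia et al. (2021).

#### Computational Complexity

| Phase | Transitions | $\lambda$ | Main evaluation cost |
|---|---|---|---|
| Annealing | $\tilde O(k\sqrt d)$ | $\tilde O(kd)$ | $\tilde O(k^{3/2}dK)$ |
| Improving the metric | $M$ in a round, $k\le M\le\tilde O(kd)$ | $\tilde O(kd)$ at first, then $\tilde O(kd/M)$ | $\tilde O(kdK)$ |
| Output | $N$ | $\tilde O(1)$ | $\tilde O(NK)$ |

The remaining cost is $\tilde O(N\sqrt n\,d^{O(1)})$, which is at most $\tilde O(N(n+d^{O(1)}))$. Sec. E gives the details and completes the proof of Theorem 2.1.

## 4 Examples

### 4.1 Generalized Linear Models

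Theorem 2.1 applies with $k=1$ to logistic, probit, Poisson, quantile and Huber regression, to hinge losses, and to censored regression with log-concave errors. Gaussian priors, Laplace priors and linear constraints also have the form (1) with $k_i=1$.

For instance, take logistic regression on $n$ observations with covariates $a_i$ and prior $\mathcal N(0,s^2I)$. Condition (2) holds with

$$r_0=\min\Big(s,\frac1{\max_i|a_i|}\Big),\qquad\Delta_0=2n+1,\qquad R_0^2=2s^2(d+2n).$$

The cost depends on the scale of the prior and covariates only through $\log(2+s\max_i|a_i|)$. The data may be separable, imbalanced or adversarial.

The table compares passes per draw for large $n$, allowing preconditioning and a warm start.

| Method | Targets | Passes per draw |
|---|---|---|
| Kook & Vempala (2026) | Log-concave | $\tilde O(d^2)$ |
| Mangoubi & Vishnoi (2019), with Klartag (2023) | Uniform on a polytope | $\tilde O(d)$ |
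| Chen et al. (2026) | Smooth, strongly log-concave | $\tilde O(1+\kappa\sqrt{d/n})$ |
| Theorem 2.1 | Any GLM with convex losses | $\tilde O(1)$ |

### 4.2 Models with Several Predictors

Softmax regression with $q$ classes has $k\le q$, so each further draw costs $\tilde O(qn+d^{O(1)})$ evaluations. This covers the output layer of a Bayesian neural network given the earlier layers. The theorem also covers one factor of a Bayesian matrix factorization given the other. The joint posteriors of those two models are not log-concave and are not covered.

## 5 Conclusion

For GLMs with convex losses, one effective posterior draw from a large dataset costs about as much as reading the data. No regularity beyond convexity is required.

The result has limits. The exponent in $d^{O(1)}$ is large and has not been optimized, so we make no claim of practical speed. Successive draws are nearly uncorrelated for all test functions, but we do not prove that they are close to independent in total variation. We also do not know whether the start-up cost or the linear dependence on $k_i$ is optimal.

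# Supplementary Material

## A Background on Log-Concave Distributions

Affine images of log-concave distributions are log-concave. We use the following facts.

**(F1)** (Lovász & Vempala, 2007.) A log-concave random vector satisfies $\Pr(|X|>t(\mathbb E|X|^2)^{1/2})\le e^{1-t}$. A real log-concave variable with standard deviation $s$ has density at most $1/s$, and it exceeds its mean with probability at least $1/e$. Consequently, a halfspace that contains a point within Mahalanobis distance $1/10$ of the mean has mass greater than $1/4$.

**(F2)** (Bobkov & Madiman, 2011; Fradelizi et al., 2016.) Under a log-concave density $e^{-V}$ on $\mathbb R^q$, we have $\mathbb EV\le\inf V+q$ and $\mathrm{Var}\,V\le q$. Moreover, $|V-\mathbb EV|=O(\sqrt{qy}+y)$ with probability at least $1-2e^{-y}$.

**(F3)** (Klartag, 2023.) The Poincaré constant of a log-concave law on $\mathbb R^d$ is $O(\log(2d)\,\|\mathrm{Cov}\|)$.

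**(F4)** There is an absolute $\delta_0\in(0,1/20)$ with the following property. If two log-concave laws are within $\delta_0$ in total variation, then the means of any linear functional differ by at most $1/1000$ standard deviations, and its standard deviations agree within a factor $1.01$.

To prove (F4), standardize the functional under the first law. Under the second law it lies in $[-10,10]$ with probability at least $0.9$. By (F1), its standard deviation, mean and fourth moment are then bounded by absolute constants. Cauchy–Schwarz shows that the first two moments differ by $O(\sqrt{\delta_0})$. We choose $C_0\ge3/\delta_0$.

**Lemma A.1.** *Let $\theta_1,\dots,\theta_M$ be a stationary chain with log-concave marginal, where $M\le\mathsf X^{O(1)}$. Suppose $\|Q-\Pi\|\le\omega$, with $\log(1/\omega)=\tilde O(1)$ sufficiently large. Let $Y$ be an affine function of $\theta$ of dimension at most $d+1$, with $\mathbb EYY^T\preceq I$ and $\mathbb E|Y|^2\le y$. Then, with high probability,*

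$$\Big\|\frac1M\sum_tY_tY_t^T-\mathbb EYY^T\Big\|=\tilde O\big(\sqrt{y/M}+y/M\big).$$

*This includes independent samples.*

*Proof.* By (F1), truncating at $|Y|^2\le b=\tilde O(y)$ has a negligible effect. Let $Z$ be the sum of the centered truncated matrices. For independent samples, the matrix Bernstein inequality (Tropp, 2012) gives

$$\Pr(\|Z\|\ge t)\le2(d+1)\exp\Big(-\frac{t^2}{2bM+2bt/3}\Big).$$

Hence $\mathbb E\,\mathrm{tr}\,Z^{2p}\le2(d+1)^2\,O\big(\sqrt{pbM}+pb\big)^{2p}$.

For the chain, expand the trace into at most $(M(d+1))^{2p}$ products of matrix entries. Each product is bounded by $(2b)^{2p}$ and involves at most $2p$ distinct times. Factoring off one time after another shows that its expectation differs from the independent case by at most $2p\,\omega\,(2b)^{2p}$. Take $p=\tilde O(1)$ and $\omega\le(M(d+1))^{-3p}$, and apply Markov's inequality. ∎

## B Details for Theorem 3.1

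**The process is well defined.** Jump rates are $O(1+|v|)$, with a constant that may depend on the instance. A jump increases $|v|^2$ by at most $w^2$, and the rate-weighted second moment of $w$ is also $O(1+|v|)$. So there is no explosion. Dynkin's formula holds in $L^2$ for $F=v\cdot\nabla u$, since $\gamma$ has all moments.

**Invariance and reversibility.** A kick is the velocity component of the reflection of $(v,w)$ in the hyperplane orthogonal to $(e,L)$. This reflection preserves Gaussian measure and changes $y$ to $-y$. Hence the measure

$$\gamma(dv)\times(\text{rate of jumping from $v$ into }dv')$$

is invariant under $(v,v')\mapsto(-v',-v)$.

Let $\Lambda(\theta,v)$ be the total jump rate. By the symmetry of $w$,

$$\Lambda(\theta,v)-\Lambda(\theta,-v)=\sum_i\mathbb E[g_i\cdot v]=v\cdot\nabla\tilde U(\theta).$$

Along almost every path on $[0,t]$, therefore,

$$e^{-\tilde U(\theta_0)}e^{-\int_0^t\Lambda(\theta_s,v_s)\,ds}=e^{-\tilde U(\theta_t)}e^{-\int_0^t\Lambda(\theta_s,-v_s)\,ds}.$$

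Together with the symmetry of the jumps, this shows that the path law started from $\tilde\pi\otimes\gamma$ is unchanged when time and velocity are both reversed. Invariance and the reversibility of $P$ follow.

**The inequalities (4).** For smooth convex $\tilde U$, integration by parts gives

$$\|\mathcal Lu\|^2=\|\nabla^2u\|^2+\mathbb E[\nabla u^T\nabla^2\tilde U\,\nabla u]\ge\|\nabla^2u\|^2.$$

Mollifications of a convex Lipschitz function converge uniformly, and their gradients converge boundedly almost everywhere. So the inequality passes to the limit. For the second inequality in (4),

$$\|\nabla u\|^2=-\langle u-\mathbb Eu,\mathcal Lu\rangle\le T\|\nabla u\|\,\|\mathcal Lu\|.$$

**Density.** Suppose $f\in L^2(\tilde\pi)$ is orthogonal to every $\mathcal Lu$. In the sense of distributions,

$$\Delta(fe^{-\tilde U})=-\mathrm{div}(fe^{-\tilde U}\nabla\tilde U).$$

Since $\nabla\tilde U$ is bounded, $f\in H^1_{\rm loc}$. Testing against $\eta^2f$ for a cutoff $\eta$ gives $\mathbb E\,\eta^2|\nabla f|^2\le4\,\mathbb Ef^2|\nabla\eta|^2$. Letting the cutoff expand shows that $f$ is constant.

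## C Proofs of Lemmas 3.1 and 3.2

### C.1 Proof of Lemma 3.1

The perspective $t\psi_i(\theta/t)$ is jointly convex. It is nonincreasing in $t$ because $\psi_i(0)=0$. This gives convexity of $\psi_{i,s}$, monotonicity in $s$, and $U^+\le\tilde U\le U$.

If $|z|_i\le ra$, convexity gives

$$(t+a)\,\psi_i\Big(\frac{\theta+z}{t+a}\Big)\le t\psi_i(\theta/t)+ab_i.$$

Therefore

$$\psi_{i,s+a}(\theta+z)\le\psi_{i,s}(\theta)+ab_i.\tag{8}$$

Directly from (5), $\psi_{i,s}\le\psi_{i,s+a}+Ga$. Combining this with (8) and $b_i\le G$ proves the Lipschitz bound. Applying (8) with $s=s_i-a$ and $|z|\le ra/\sigma$, and using $\varphi_i\ge0$, proves (6).

Let $s^+=1+J_*\xi$. For a given $\theta$, choose minimizers $t_i$ in (5) with $s=s^+$, and let $t_*$ be the largest. Then

$$U^+(\theta)\ge t\,U(\theta/t)+G(t_*-s^+)\qquad\text{for every }t\ge t_*.$$

Averaging over $t\ge t_*$ with an exponential weight gives

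$$e^{-U^+(\theta)}\le\int_{s^+}^\infty Ge^{-G(t-s^+)}e^{-tU(\theta/t)}\,dt.$$

For $t\ge1$,

$$\int e^{-tU(\theta/t)}d\theta=t^d\int e^{-tU}\le e^{(t-1)D}\int e^{-U}.$$

The ratio of the two normalizing constants is therefore at most

$$e^{(s^+-1)D}\frac{G}{G-D}\le1+\frac3{C_0}.\qquad∎$$

### C.2 Proof of Lemma 3.2

Write $\Phi=\sum_i\varphi_i$ and $\Phi^-=\sum_i\psi_{i,s_i-\xi}$.

**Bounding $\Phi$.** Fix the shifts, and let $\tilde\mu$ be the mean of $\tilde\pi$. By (F4) and the calibration, $|\tilde\mu|_i\le1/50$ for every $i$. Hence $\Phi(\tilde\mu)\le\sum_ib_i$. Since $\tilde U-\Phi$ is linear, (F2) gives

$$\mathbb E\Phi=\mathbb E\tilde U-\tilde U(\tilde\mu)+\Phi(\tilde\mu)\le D.$$

The centered log-concave variable

$$X=g_0\cdot(\theta-\tilde\mu)=\tilde U(\theta)-\tilde U(\tilde\mu)-\Phi(\theta)+\Phi(\tilde\mu)$$

thus has $\mathbb E|X|\le4D$. By the density bound in (F1), its standard deviation is $O(D)$. Facts (F1) and (F2) now imply that, with high probability,

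$$\Phi(\theta)=\tilde O(D),\qquad\max_i|\theta|_i=\tilde O(\sqrt k).\tag{9}$$

**Comparing $\Phi^-$ with $\Phi$.** Now fix a point $\theta$ satisfying the second bound in (9), and let the shifts be random. By the Lipschitz bound, every $\psi_{i,s}(\theta)$ lies in $[0,H_0]$ with $H_0=\tilde O(D\sqrt k)$.

We have $\Pr(J_i=j)=2\Pr(J_i=j-1)$ for $j\ge1$, and $\Pr(J_i=0)\le1/n$. Therefore

$$\mathbb E_J\Phi^-\le2\,\mathbb E_J\Phi+H_0.$$

Both sums have independent terms in $[0,H_0]$. Chernoff bounds show that, with high probability,

$$\Phi^-\le2\,\mathbb E_J\Phi^-+\tilde O(H_0),\qquad\Phi\ge\tfrac12\mathbb E_J\Phi-\tilde O(H_0).$$

So $\Phi^-\le8\Phi+\tilde O(H_0)$.

In the lemma, $\theta$ depends on the shifts. However, Lemma 3.1 gives $\tilde\pi\le2\pi^+$, where $\pi^+\propto e^{-U^+}$ does not depend on them. The joint law is thus at most twice a product law, and the failure probability of the Chernoff bounds at most doubles. With (9), this proves $\Phi^-\le H$.

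**Bounding the forces.** On $\mathcal G$, summing (6) with $a=\xi$ gives $\sum_i|\nabla\varphi_i|=\tilde O(DH)$. Off $\mathcal G$ the sum is at most $2nG\sigma/r$. Since $\mathbb E_{\tilde\pi}\nabla\tilde U=0$ for every value of the shifts,

$$|g_0|\le\mathbb E_{J,\theta}\sum_i|\nabla\varphi_i|=\tilde O(DH).\qquad∎$$

## D Proof of Theorem 3.2

The setup evaluates each term at $c$ and at the $m$ calibration points, which is within the stated cost.

### D.1 The Ideal Kernel

Consider (3) with forces $g_0$ and $g_i=\nabla\varphi_i+\zeta$, and with $L=\max(L_0,4TS)$. We call this the *ideal process*. Theorem 3.1 applies to it, and $L=L_0$ on $\mathcal G$.

Choose $j_0$ so that $P_1=P^{j_0}$ is within a small constant multiple of $\omega$ of the mean operator $\tilde\Pi$ on $L^2(\tilde\pi)$. Let $\chi=e^{\tilde U-U}\le1$, viewed also as a multiplication operator. Then $\pi=\chi\tilde\pi/\mathbb E_{\tilde\pi}\chi$, and $\mathbb E_{\tilde\pi}\chi\ge0.9$. In particular $\pi\le2\tilde\pi$.

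The first returned point has kernel

$$Q=\sum_{j\ge0}\big(P_1(1-\chi)\big)^jP_1\chi.$$

Each operator $\chi(P_1(1-\chi))^jP_1\chi$ is self-adjoint on $L^2(\tilde\pi)$. So $Q$ is $\pi$-reversible.

Since $\|\tilde\Pi(1-\chi)\|\le\sqrt{0.1}$, we have $\|P_1(1-\chi)\|\le1/2$. The series therefore converges, and the number of blocks has a geometric tail. If $\mathbb E_\pi f=0$, then $\tilde\Pi\chi f=0$, so $\|P_1\chi f\|$ is at most a small multiple of $\omega\|f\|_{L^2(\pi)}$. This gives $\|Q-\Pi\|\le\omega$.

With high probability, a transition has $\tilde O(1)$ flights and lasts for time $\tilde O(T)$. Its initial law is at most $4\tilde\pi$. Up to a factor $4$, we may therefore bound probabilities and expected costs for the stationary ideal process over that time.

### D.2 Validity of the Schedule

At each fixed time, $v$ is standard Gaussian and independent of $\theta$. The derivative of $\rho_i(\theta_t)$ is $-\nabla p_i(\theta_t)\cdot v_t$, which is conditionally Gaussian with standard deviation at most $\sigma/r$.

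For a suitable $\bar v=\tilde O(1)$, the expectation of $\sum_i\int(|\dot\rho_i|-\bar v)_+\,dt$ is negligible. By Markov's inequality, with high probability, for all $i$ and all times $t,t'$,

$$|\rho_i(\theta_t)-\rho_i(\theta_{t'})|\le\bar v|t-t'|+\xi/32.\tag{10}$$

Suppose that a check selects $a$. A passed test means $\rho_i\ge a$. Either the test at $2a$ failed, so that $\rho_i\le2a$, or else $a>1/4$ and $\rho_i\le2<8a$. The term then stays dark for time $a/(4\bar v)$. By (10), throughout that interval,

$$\xi/8\le a/2\le\rho_i\le9a.\tag{11}$$

So (7) makes $\Gamma_i$ a valid force bound while $i$ is dark. The Lipschitz bound makes it valid while $i$ is bright.

If all tests fail, then $\rho_i\le\xi/4$. By Lemma 3.2, with high probability $\theta\in\mathcal G$ at every multiple of $h$. By (7), the number of bright terms is then always at most

$$(D+2H)/\tau=\tilde O(\sqrt n\,d^{O(1)}).\tag{12}$$

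### D.3 The Number of Checks

Let $\nu\propto e^{-V}$ be the law of $A_i\theta$ under $\tilde\pi$. The set $\{V\ge V(0)\}$ contains a halfspace through the origin. That halfspace has mass greater than $1/4$, by (F1) and (F4). Markov's inequality and (F2) give $V(0)-\inf V\le4k_i$.

Convexity then gives $V((1-t)u)\le V(u)+4k_it$. For every convex set $E$ containing the origin,

$$\nu((1-t)E)\ge(1-t)^{k_i}e^{-4k_it}\nu(E)\ge(1-5k_it)\,\nu(E).$$

Apply this to the image under $A_i$ of $\{p_i\le s_i\}$. We obtain

$$\tilde\pi(0\le\rho_i<t)\le5k_it\qquad(0<t<1).\tag{13}$$

By (11), the number of checks that make term $i$ dark is at most

$$1+36\,\bar v\int\frac{\mathbf 1\{\rho_i(\theta_t)\ge\xi/8\}}{\rho_i(\theta_t)}\,dt.$$

By stationarity and (13), its expectation is $\tilde O(k_iT)$.

Each check uses $\tilde O(1)$ evaluations. It also uses $\tilde O(\mathrm{nnz}(A_i))$ operations, because we store $\theta$ in the original coordinates at the multiples of $h$ and keep a list of the terms due at each one. These checks therefore cost $\tilde O(TK)$ evaluations and $\tilde O(TW)$ operations in total.

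By (12), the checks that make a term bright cost $\tilde O(\sqrt n\,d^{O(1)})$.

### D.4 Kicks and Numerical Error

By (12) and the definition of the force bounds,

$$\sum_{i=0}^n\Gamma_i=\tilde O(\sqrt n\,d^{O(1)}).$$

Also $L_0$ and $T$ are $\tilde O(d^{O(1)})$, and $\mathbb E|v|\le\sqrt d$. The expected number of proposed kicks is thus $\tilde O(\sqrt n\,d^{O(1)})$. We generate the dark proposals by choosing an index uniformly and discarding it if it is bright.

**Values of $\varphi_i$.** The objective in (5) is convex in $t$. Its subgradient is available from one evaluation. If the queried point is not interior to the domain, then no minimizer lies to the left of $t$. Doubling and bisection therefore bracket a minimizer.

All slopes of the objective are at most $G$, so a point just to the right of the bracket gives an accurate value. This computes $\varphi_i$ with negligible error in $\tilde O(1)$ evaluations. It also implements the output step with negligible error, using $\tilde O(n)$ evaluations and $\tilde O(W)$ operations.

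**Gradients of $\varphi_i$.** We use forward differences with step $h'$, and values accurate to $h'^2$. For a coordinate vector $e$, convexity gives

$$0\le\frac{\varphi_i(\theta+h'e)-\varphi_i(\theta)}{h'}-\partial_e\varphi_i(\theta)\le\partial_e\varphi_i(\theta+h'e)-\partial_e\varphi_i(\theta).$$

Translating $\tilde\pi$ by $h'e$ changes it by at most $h'\,\mathrm{Lip}(\tilde U)$ in total variation. The expectation of the right side is therefore at most $2h'\,\mathrm{Lip}(\varphi_i)\,\mathrm{Lip}(\tilde U)$, which is negligible for $\log(1/h')=\tilde O(1)$.

An error $x$ in the gradient changes the law of $\nabla\varphi_i+\zeta$ by at most $nd|x|$ in total variation. Each proposal costs $\tilde O(d^{O(1)})$.

**Coupling.** Couple the jumps of Algorithm 1 and of the ideal process maximally. As long as (10) holds, their jump intensities differ only when $\theta\notin\mathcal G$, or because of the numerical error. Both intensities are at most $\mathsf X^{O(1)}(1+|v|)$.

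By stationarity, Lemma 3.2 and the error bound above, the expected integral of their difference is negligible. This integral bounds the probability that the processes separate. Adding the costs, with $T=\tilde O(\sqrt\lambda)$, proves the theorem. ∎

## E Proof of Theorem 2.1

Call two log-concave laws *neighbors* if their log density ratio is at most $\delta_0/4$ in absolute value, outside a set that is negligible under both. Then (F4) applies to them. Each is also negligibly close to a law bounded by twice the other.

### E.1 A Calibration and a First Metric

**Lemma E.1.** *Let $\pi$ have the form (1). From $m=\tilde O(k)$ independent samples of a neighbor of $\pi$, we obtain with high probability a calibration and a $\Lambda$-metric $\Sigma_0$, where $\Lambda=\tilde O(kd)$. Moreover,*

$$\mathrm{tr}(\Sigma_0^{-1}C')\le\Lambda,\qquad\text{where }C'=\mathbb E_\pi(\theta-c)(\theta-c)^T.$$

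*The cost is $\tilde O(kW+d^{O(1)})$ operations.*

*Proof.* The bound on $U(z_j)$ follows from (F2). Apply Lemma A.1 to the standardized vector $A_i\theta$ with a coordinate $1$ appended, and then use (F4). This gives $|c-\mu|_i\le1/100$. It also shows that the sample covariance $\hat C_i$ of the $A_iz_j$ is within a factor $2$ of $A_iCA_i^T$.

Halfspaces in $\mathbb R^{k_i}$ have VC dimension $k_i+1$. By the $\epsilon$-net theorem (Haussler & Welzl, 1987), with high probability the points $A_iz_j$ meet every halfspace of mass at least $1/5$ under the sampling law. By (F1), this includes every halfspace containing a point $A_i\theta$ with $|\theta-c|_i\le r$. The separating hyperplane theorem now gives the convex hull condition.

Put $B_i=\hat C_i^{-1/2}A_i$. For an index set $I$, let

$$M_I=\frac{2d}{|I|}\sum_{i\in I}B_i^TB_i.$$

The scores $\mathrm{tr}(B_iM_I^+B_i^T)$ sum to at most $|I|/2$ over $i\in I$, so at least half of them are at most $1$. Estimate the scores within a factor $2$, and remove the $\lceil|I|/2\rceil$ indices with the smallest estimates. Each removed index satisfies $B_i^TB_i\preceq4M_I$.

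Start with all indices and repeat until none remain. Let $M_*$ be the sum of the $O(\log(2n))$ matrices $M_I$. Then $B_i^TB_i\preceq4M_*$ for every $i$. Since $\mathrm{tr}(B_iC'B_i^T)\le3k$, we also have $\mathrm{tr}(M_*C')=\tilde O(kd)$. Any factor-$2$ approximation of $M_*^{-1}$ can therefore serve as $\Sigma_0$.

For a matrix $B$ with $d$ columns, factor-$2$ approximations of all leverage scores and of $B^TB$ can be computed with high probability in $\tilde O(\mathrm{nnz}(B)+d^{O(1)})$ operations (Cohen et al., 2015). Our scores are rescaled sums of leverage scores, and $\sum_i\mathrm{nnz}(B_i)\le W$. Forming the $\hat C_i$ and $B_i$ takes $\tilde O(kW)$ operations. ∎

### E.2 Annealing

Let $\pi_{\beta,\alpha}\propto\exp(-\beta U-\alpha|\theta|^2/2)$. It has the form (1) with $d$ extra scalar terms, which changes $K$ and $W$ by at most a factor $2$.

Put $\beta_0=1/\Delta_0$, $\alpha_0=\mathsf X^a/r_0^2$ and $\alpha_*=\mathsf X^{-a}/R_0^2$, for a large constant $a$. By (2) and convexity, $\beta_0|U(\theta)-U(0)|\le|\theta|/r_0$ on the ball of radius $r_0$, and $\beta_0(U-U(0))\ge-1$ everywhere. Hence $\pi_{\beta_0,\alpha_0}$ is negligibly close to $\mathcal N(0,I/\alpha_0)$. Also $\pi_{1,\alpha_*}$ is negligibly close to $\pi$.

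We connect these two laws in two stages, with multiplicative steps $1\pm1/\tilde O(\sqrt d)$.

1. Keep $\beta=\beta_0$ and decrease $\alpha$ to $\beta_0\alpha_*$.
2. Keep $\alpha=\beta\alpha_*$ and increase $\beta$ to $1$.

In the first stage the law is $\alpha$-strongly log-concave, and its mode $x_*$ satisfies $\alpha|x_*|^2\le2$. By (F2), $\alpha\,\mathbb E|\theta|^2=O(d)$. Lipschitz functions of $\sqrt\alpha\,\theta$ have Gaussian concentration (Ledoux, 2001). So $\alpha|\theta|^2$ has variance $O(d)$, and it lies within $\tilde O(\sqrt d)$ of its mean with high probability.

In the second stage, (F2) gives the same two bounds for $\beta(U+\alpha_*|\theta|^2/2)$.

Consider a step of relative size $\kappa$ in either stage. The unnormalized log density ratio fluctuates by $\tilde O(\kappa\sqrt d)$ under both laws. Its two means differ by $O(\kappa^2d)$, by integrating the variance along the step. The logarithm of the ratio of normalizing constants lies between those means, by Jensen's inequality. Consecutive laws are therefore neighbors, and there are $\tilde O(\sqrt d)$ of them.

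Maintain two groups of $m$ points, initially independent Gaussians. To advance one step, do the following.

1. Use the second group in Lemma E.1 for the new target. Apply Algorithm 1, with a negligible $\omega$, independently to each point of the first group.
2. Use the updated first group in Lemma E.1, and update the second group in the same way.

Condition on the group that supplies the calibration, and on the shifts. Up to negligible error, the points being updated are independent and have laws bounded by twice the new target. By Theorem 3.2, their updated laws are negligibly close to that target, whatever the conditioning.

By induction, the joint law of all $2m$ points stays negligibly close to the product of the current target. At the end we have $2m$ independent samples from $\pi$, up to negligible error. This uses $\tilde O(k\sqrt d)$ transitions with $\lambda=\tilde O(kd)$.

### E.3 Improving the Metric

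Use one group to obtain a calibration and $\Sigma_0$ for $\pi$. Use a different point of the other group to start each run below. There are enough points because $m$ includes a polylogarithmic factor. Each starting point is then independent of the metric used in its run.

Run $M\ge k$ transitions with the current metric, and set

$$\hat C=\frac1M\sum_t(\theta_t-c)(\theta_t-c)^T,\qquad\Sigma_{\rm new}=\Sigma_0+\hat C.$$

Apply Lemma A.1 to $\frac12(A_iCA_i^T)^{-1/2}A_i(\theta-c)$. Since $M\ge k$, this gives $A_i\hat CA_i^T\preceq\tilde O(1)\,A_iCA_i^T$ for every $i$. This bound does not depend on the preceding metric, so no factors accumulate over the runs.

Next apply the lemma to $Y=(C'+b\Sigma_0)^{-1/2}(\theta-c)$, for which $\mathbb E|Y|^2\le\Lambda/b$. With a sufficiently large $b=\tilde O(\Lambda/M)$, we obtain

$$\hat C\succeq C'-\tfrac12(C'+b\Sigma_0).$$

Therefore $C\preceq C'\preceq2\hat C+b\Sigma_0$, and $\Sigma_{\rm new}$ is an $\tilde O(1+\Lambda/M)$-metric.

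Use $M=k,2k,4k,\dots$ until $M\ge\Lambda$. Apart from the additive term in Theorem 3.2, the first run costs $\tilde O(k\sqrt\Lambda\,K)$ evaluations, and each later run costs $\tilde O(\sqrt{M\Lambda}\,K)$. The total is $\tilde O(kdK)$. The last run yields an $\tilde O(1)$-metric.

### E.4 The Output

From one more unused point, run $N$ transitions with this metric and $\omega\le\epsilon$. Given the calibration, the metric and the shifts, the ideal chain is stationary and $\pi$-reversible. The algorithm's output is negligibly close in total variation to a mixture of such chains.

There are $\tilde O(d^2+N)$ transitions in all. Their additive costs sum to $\tilde O(N\sqrt n\,d^{O(1)})$, and $\sqrt n\,d^a\le n+d^{2a}$ for any $a$. Off the negligible failure events, the expected costs are therefore those stated in the theorem.

Finally, stop and return arbitrary points if either cost exceeds $8/\epsilon$ times its bound. By Markov's inequality, this adds at most $\epsilon/4$ to the error. It also limits the contribution of the negligible failure events to the expected cost, so the bounds hold unconditionally. The total variation error is at most $\epsilon$. ∎
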